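# Existence and classification of quantized blowup rates for the equivariant Landau–Lifshitz flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider 1-equivariant solutions of the Landau–Lifshitz flow from $\mathbb R^2$ to $\mathbb S^2$, with any exchange constant $\rho_1\in\mathbb R$ and any damping $\rho_2>0$. For every integer $L\ge1$ we construct smooth data, arbitrarily close to the ground state, whose solution blows up at the rate $(T-t)^L|\log(T-t)|^{-2L/(2L-1)}$. Conversely, every solution that blows up by concentrating one bubble has one of these rates and a convergent phase, unless its scale vanishes to infinite order at the blowup time. For $\rho_1=0$ we rule out this exception, which gives the complete list of single-bubble rates for the 1-equivariant harmonic map heat flow.

## 1. Introduction

### 1.1. Setting of the problem

The Landau–Lifshitz flow with exchange constant $\rho_1\in\mathbb R$ and Gilbert damping $\rho_2>0$ is
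$$u_t=\rho_1\,u\wedge\Delta u-\rho_2\,u\wedge(u\wedge\Delta u),\qquad u(t,\cdot):\mathbb R^2\to\mathbb S^2.\tag{1.1}$$
The Dirichlet energy $E(u)=\int|\nabla u|^2dx$ satisfies $\frac d{dt}E=-2\rho_2\int|u\wedge\Delta u|^2dx$. The scaling $u\mapsto u(\ell^2t,\ell x)$ preserves both the equation and the energy.

Write $\mathbb R^3=\mathbb C\times\mathbb R$, and let $\mathbf k=(0,1)$ be the north pole. A map is *1-equivariant* if $u=(e^{i\theta}\phi(r),v_3(r))$ in polar coordinates, and $v=(\phi,v_3)$ is its *profile*. The profiles
$$Q_z(r)=\Big(\frac{2zr}{r^2+|z|^2},\ \frac{|z|^2-r^2}{|z|^2+r^2}\Big),\qquad z\in\mathbb C\setminus\{0\},$$
define harmonic maps of energy $8\pi$, which we denote by the same letter. The modulus $\lambda=|z|$ is the scale, $\arg z$ is the phase, and $Q=Q_1$ is the ground state. All our solutions are 1-equivariant and smooth, with $\nabla u\in C([0,T);H^j)$ for every $j$. A solution *blows up at* $T$ if $T<\infty$ is its maximal time of existence.

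### 1.2. Related geometric flows

For $\rho_1=0$, equation (1.1) is the harmonic map heat flow. Its corotational solutions $v=(\sin\varphi,\cos\varphi)$ solve, when $\rho_2=1$,
$$\varphi_t=\varphi_{rr}+\frac{\varphi_r}r-\frac{\sin2\varphi}{2r^2}.\tag{1.2}$$
Blowup was discovered by Chang, Ding and Ye [CDY]. Van den Berg, Hulshof and King [BHK] predicted the rates
$$\lambda_L(t)=\frac{(T-t)^L}{|\log(T-t)|^{\frac{2L}{2L-1}}},\qquad L=1,2,\dots,\tag{1.3}$$
and Raphaël and Schweyer [RS1, RS2] constructed solutions with each of them. See Dávila, del Pino and Wei [DPW] for $L=1$ without symmetry. Building on Jendrej and Lawrie [JL], T. Kim [K] proved that every blowup of (1.2) has exactly one bubble, and left the classification of its scale as an open problem. In higher equivariance classes there is no finite-time blowup [KM, JK].

For the Schrödinger map flow ($\rho_2=0$), Merle, Raphaël and Rodnianski [MRR] obtained the rate $\lambda_1$. Jendrej, Xu, Yuan and Zhao [JXYZ] recently obtained every $\lambda_L$.

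For $\rho_1\ne0$ and $\rho_2>0$, formal asymptotics are due to van den Berg and Williams [BW]. Xu and Zhao [XZ] constructed smooth equivariant solutions near $Q$ with rate $\lambda_1$ and convergent phase. Wei, Zhang and Zhou [WZZ] obtained the same rate, without symmetry, at several points. The solutions studied by Han and Tan [HT] concentrate backward in time and are not our concern here. To our knowledge, no rate $\lambda_L$ with $L\ge2$ has been constructed for these coefficients, and the rates have not been classified for any coefficients.

### 1.3. Statement of the result

We say that a blowup solution has *index* $L$ if there are $z_*\in\mathbb C\setminus\{0\}$ and $u^*\in\dot H^1$, with $\Delta u^*\in L^2$, such that
$$u(t)-Q_{z(t)}\to u^*\quad\text{in }\dot H^1\text{ as }t\to T\tag{1.4}$$
with $z(t)=z_*\lambda_L(t)$. In particular the bubble has a limiting phase. We call the solution *flat* if (1.4) holds for some $z(t)$ with $|z(t)|=O((T-t)^j)$ for all $j$.

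**Theorem 1.1 (Existence of all quantized rates).** *Let $\rho_1\in\mathbb R$, $\rho_2>0$ and $L\ge1$. There are smooth 1-equivariant data, equal to $Q$ outside a compact set and arbitrarily close to $Q$ in $\dot H^1$, whose solution blows up in finite time with index $L$.*

**Theorem 1.2 (Classification).** *Let $\rho_1\in\mathbb R$ and $\rho_2>0$. There is $\delta_0>0$ with the following property. Let $u$ blow up at $T$. Assume that $u(t,0)=\mathbf k$ and that, for some $r_0>0$ and all $t$ close to $T$,*
$$\int_{|x|<r_0}|\nabla u(t)|^2dx\le4\pi\big(1-v_3(t,r_0)\big)+2\pi\delta_0^2.\tag{1.5}$$
*Then either $u$ has index $L$ for some integer $L\ge1$, or $u$ is flat. If $\rho_1=0$, then $u$ is not flat.*

**Corollary 1.3 (Corotational heat flow).** *Every finite-energy solution of (1.2) that blows up in finite time does so with scale $\lambda(t)=(C+o(1))\lambda_L(t)$, for some $C>0$ and some integer $L\ge1$.*

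**Comments on the result.**

1. *On the construction.* The case $L=1$ of Theorem 1.1 is the blowup regime of [XZ]. We prescribe $T$ and adjust $L$ complex parameters, in agreement with the codimension $2L-1$ found in [JXYZ]. We do not claim that these data form a manifold.

2. *On the hypothesis.* Condition (1.5) says that the energy near the origin is close to its topological lower bound. It places no restriction on $u$ away from the origin. By (2.3) below, it holds whenever $u_0(0)=\mathbf k$, $u_0(\infty)=-\mathbf k$ and $E(u_0)\le E(Q)+2\pi\delta_0^2$. Thus Theorem 1.2 covers every equivariant blowup near the ground state.

3. *On the flat case.* For $\rho_1\ne0$ we neither construct nor exclude flat solutions. Our unique continuation argument needs a self-adjoint operator. For all coefficients, Theorem 1.2 does exclude every other power law, every other logarithmic correction to a power law, and winding of the phase at such rates.

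4. *On the corollary.* It uses the one-bubble theorem of the preprint [K], recalled in Section 6. The two theorems rely only on the standard regularity theory of Section 2.1.

**Notation.** We put $a=\rho_2-i\rho_1$ and identify $\mathbb C$ with $\mathbb C\times\{0\}$. Unless a differential is displayed, spatial integrals and $L^2$ norms are taken with respect to $r\,dr$. The constants $C$ (large) and $c$ (small) may change from line to line. They depend on $a$ and on an integer $n$ introduced below. From Step 2 of Proposition 5.1 to the end of Section 6 they may also depend on $u$. The smooth cutoff $\chi$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

### 1.4. Strategy of the proof

We use neither an approximate solution nor high-order energies.

*Step 1. Reduction to a linear equation.* We work with the Bogomol'nyi field $w$, which vanishes on the maps $Q_z$. It is the basic unknown in [CSU, GNT], and its decay is used without symmetry in [SW]. It obeys an exact energy identity. Its horizontal part $p$ almost solves $p_t=a\Delta p$, and the bubble acts as a small hole whose effect is logarithmically small.

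*Step 2. The dominant mode.* Let $s=-\log(T-t)$ and $\ell=\sqrt{T-t}$. A dichotomy in the style of Filippas–Kohn [FK] and Herrero–Velázquez [HV] shows that either $w$ vanishes to infinite order at $(T,0)$, or it is asymptotic to a caloric polynomial of degree $2L-2$ with a slowly varying coefficient $b$. Related classifications for other equations appear in [M, JKKK].

*Step 3. The rate.* We justify, in an averaged sense, the system
$$z_t\approx\frac{a\,b\,\ell^{2L-2}}{2\log(\ell/\lambda)},\qquad b_s\approx\frac{Lz}{a\,\ell^{2L}},$$
which corresponds to the formal matching of [BHK, BW]. The coefficient $a$ cancels and (1.3) follows. The main difficulty is that no lower bound on $\lambda$ is known in advance. We obtain one by showing that a very small bubble moves along a straight line in the $z$-plane, so that $|z|$ cannot have a very small near-maximum.

*Step 4. Flat solutions and the construction.* For $\rho_1=0$ we use a Carleman estimate based on spectral gaps, as in [Ch, E], adapted to the presence of the hole. Theorem 1.1 follows from the estimates of Steps 1–3 and a degree argument.

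**Structure of the paper.** Section 2 introduces $w$ and $z$. Section 3 compares $w$ with the linear flow, and Section 4 gives the motion of the bubble. Sections 5 and 6 prove Theorem 1.2 and Corollary 1.3. Section 7 proves Theorem 1.1.

## 2. The 1-equivariant flow and the Bogomol'nyi field

### 2.1. Regularity

We use the following standard facts; see [St] for $\rho_1=0$ and [GH, Ha] in general.

The Cauchy problem is locally well posed, with continuous dependence on $(u_0,\nabla u_0)\in L^\infty\times H^j$ for large $j$. The flow preserves equivariance and the values $v(t,0)$ and $v(t,\infty)$.

There is $\varepsilon_*>0$ such that, if the energy of $u(t)$ in $B_R(x)$ is at most $\varepsilon_*$ for $t_1-R^2\le t<t_1$, then for $j\ge1$
$$R^{j+1}|\nabla^ju|\lesssim_j\|\nabla u\|_{L^2([t_1-R^2,t_1)\times B_R(x))}\quad\text{on }[t_1-R^2/4,t_1)\times B_{R/2}(x).\tag{2.1}$$
This is small-energy regularity, followed by interior estimates for the linear system solved by $\nabla u$. If one radius $R$ works for all $x$ and all $t$ near $T$, the solution continues past $T$.

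By equivariance, the energy in $B_R(x)$ is $O(E\,R/|x|)$ for $R\le|x|/2$. Hence energy can concentrate only at the origin, and $\nabla u(t)$ converges in $H^j(|x|>R)$ as $t\to T$, for all $j$ and all $R>0$.

### 2.2. The equation for the Bogomol'nyi field

Set
$$\sigma=1+v_3,\qquad w=v_r+\frac{\mathbf k-v_3v}r=(p,w_3),\qquad e(t,r)=\|w(t)\|_{L^2(0,r)}.\tag{2.2}$$
We have $|\nabla u|^2=|w|^2-\frac2r\partial_rv_3$. So, when $v(0)=\mathbf k$,
$$\int_{|x|<r}|\nabla u|^2dx=2\pi e(r)^2+4\pi(1-v_3(r)),\tag{2.3}$$
and (1.5) means $e(t,r_0)\le\delta_0$.

Let $D_r$ and $D_t$ denote differentiation followed by projection onto $T_v\mathbb S^2$. Let $\tau=(\tau_\perp,\tau_3)$ be the profile of $\Delta u+|\nabla u|^2u$. Direct computation gives
$$\tau=D_rw+\frac\sigma rw,\qquad v_t=\rho_2\tau+\rho_1v\wedge\tau,\qquad D_tw=D_rv_t-\frac{v_3}rv_t.\tag{2.4}$$
In particular $|v_t|=|a||\tau|$, and for any weight $\omega$,
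$$\frac d{dt}\int|w|^2\omega=-2\rho_2\int|\tau|^2\omega-2\int v_t\cdot w\,\omega_r+\int|w|^2\omega_t.\tag{2.5}$$

Every tangent vector $X$ satisfies $|X_3|\le|\phi||X|$, and $|\phi|^2\le2\sigma$. With $\mu=\sigma\phi/r$ we get
$$p+\mu=\phi_r+\frac\phi r,\qquad|\mu_t|\lesssim\frac\sigma r|\tau|.\tag{2.6}$$
The horizontal parts of (2.4) are
$$\phi_t=a\tau_\perp+i\rho_1(\sigma\tau_\perp-\tau_3\phi),\qquad\tau_\perp=p_r+\Big(|w|^2-\frac{w_3}r\Big)\phi+\frac\sigma rp.$$
Put $\mathcal R=\sigma|\tau|+\frac\sigma r|w|+|\phi||w|^2$. Then
$$|\phi_t-a\tau_\perp|+|p_r-\tau_\perp|\lesssim\mathcal R,\qquad|v_t\cdot w-\operatorname{Re}(a\tau_\perp\bar p)|\lesssim\sigma|\tau||w|.\tag{2.7}$$
Consequently, if $\psi$ is radial, rapidly decaying and solves $\psi_t+a\Delta\psi=0$, then
$$\frac d{dt}\int(p+\mu)\psi=\int\mu\psi_t+O\Big(\int\mathcal R|\psi_r|\Big).\tag{2.8}$$

### 2.3. The parameter of the bubble

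Fix a small $\delta_1>0$, and let $r_0\in(0,\infty]$. We call $v$ *admissible* if $v(0)=\mathbf k$, $e(r_0)\le\delta_1$, and $v_3$ vanishes somewhere in $(0,r_0/4)$. For such $v$ define
$$z=c_*\int_0^{r_0}\phi\,\big(\tfrac14-v_3^2\big)_+dr,\qquad\lambda=|z|,\tag{2.9}$$
where $c_*$ is chosen so that the formula, with $r_0=\infty$, returns $z$ on $Q_z$. This parameter depends continuously on $v$.

**Lemma 2.1 (Static estimates).** *Let $v$ be admissible. Then $z\ne0$, and for all $r>0$,*
$$|v-Q_z|(r)\lesssim e(\max(r,3\lambda)),\qquad\sqrt{\sigma(r)}\lesssim\frac\lambda{r+\lambda}+e(r),\tag{2.10}$$
$$\|\nabla(u-Q_z)\|_{L^2(B_R)}\lesssim e(R)\quad\text{for }3\lambda\le R\le r_0,\tag{2.11}$$
$$|w(r)|\lesssim\big(1+\log_+(r/\lambda)\big)^{1/2}\|\tau\|_{L^2(0,r)}.\tag{2.12}$$
*If $\lambda/R+e(R)$ is small enough, then for $r\le R/2$,*
$$|w(r)|\lesssim(R/r)^{1/8}\big(R^{-1}e(R)+\|\tau\|_{L^2(0,R)}\big).\tag{2.13}$$

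**Proof of Lemma 2.1.** Let $f=\phi/(1-v_3)$ be the stereographic coordinate; for $Q_z$ it equals $z/r$. The projection is conformal and maps $w$ to $r^{-1}(rf)_r$. Therefore
$$|(rf)_r|=\tfrac12(1+|f|^2)\,r|w|,\qquad\Big|\Big(\frac1{rf}\Big)_r\Big|=\tfrac12(1+|f|^{-2})\frac{|w|}r.\tag{2.14}$$
Let $\lambda'$ be the first zero of $v_3$, and $z'=\lambda'\phi(\lambda')$. For $r\ge\lambda'$, as long as $e(r)\le\frac14$, a continuity argument gives $|f|\le2$ and
$$|f-z'/r|\le\frac5{2r}\int_0^r|w|\le2e(r).$$
For $r\le\lambda'$ we have $|f|\ge1$, so
$$|1/f-r/z'|\le r\int_r^{\lambda'}|w|\frac{dr'}{r'}\le e(\lambda').$$
Hence $|v-Q_{z'}|\lesssim e(\max(r,\lambda'))$ for all $r$, the bound being trivial when $e(r)>\frac14$. By Hardy's inequalities, the same two formulas give $\|(v-Q_{z'})/r\|_{L^2(0,R)}\lesssim e(R)$ for $\lambda'\le R\le r_0$. Moreover $\partial_r(v-Q_{z'})=w+O(|v-Q_{z'}|/r)$.

The integrand in (2.9) is thus supported in $[\lambda'/2,2\lambda']$, and $|z-z'|\lesssim\lambda'e(2\lambda')$. This proves (2.10) and (2.11), since $2\sigma=|v+\mathbf k|^2$.

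By (2.4), $\big|\partial_r|w|+\frac\sigma r|w|\big|\le|\tau|$ almost everywhere. On $(0,\lambda')$ we have $\sigma\ge1$, so $\partial_r(r|w|)\le r|\tau|$. Everywhere we have $\partial_r|w|\le|\tau|$. These two inequalities give (2.12).

Under the last hypothesis, $\sigma\le\frac18$ on $[C\lambda,R]$, so $\partial_r(r^{1/8}|w|)\ge-r^{1/8}|\tau|$ there. Integrate from a point of $[R/2,R]$ where $|w|\lesssim e(R)/R$. For $r\le C\lambda$ use (2.12). This gives (2.13). ∎

The next argument is a variant of one by Topping [T].

**Lemma 2.2 (Upper bound on the scale).** *Let $u$ blow up at $T$, with $v(t,0)=\mathbf k$ and $e(t,r_0)\le\delta_1$ for $t$ near $T$. Then $v(t)$ is admissible for $t$ near $T$, $\lambda(t)=o(\sqrt{T-t})$, and*
$$\lambda(t)\lesssim\int_t^T\|\tau(t')\|_{L^2(0,\sqrt{T-t})}\,dt'.\tag{2.15}$$

**Proof of Lemma 2.2.** If $v_3>0$ on $(0,r_1)$ with $r_1\le r_0$, then (2.14) gives $|1/f|\le r/r_1+\delta_1$ there. By (2.3), the energy in $B_r$ is then $O(\delta_1^2+r^2/r_1^2)$. We take $\delta_1^2\ll\varepsilon_*$. Since $u$ blows up, the first zero of $v_3(t_j)$ must tend to $0$ along some sequence $t_j\to T$.

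Fix $t$, and let $r_t$ be the minimum of $1$, $r_0$ and the first zero of $v_3(t)$. On $[r_t/2,r_t]$ we have $v_3(t)\ge0$, while $v_3(t_j)\le-\frac12$ for large $j$. Thus
$$r_t\lesssim\int_t^T\|v_t\|_{L^2(0,r_t)}dt'.$$
The right side is $o(\sqrt{T-t})$ because the total dissipation is finite. All the claims follow. ∎

## 3. Approximation by the linear flow

Fix an integer $n\ge0$, and put
$$m=2n+4,\qquad\omega=(1+r^2)^{-m},\qquad\|g\|_\ell^2=\ell^{-2}\int|g|^2\omega(r/\ell).\tag{3.1}$$
In this section $u$ is admissible on $I=[t_0,t_1]$, where $t_1\le t_0+\ell^2$. Let $N>0$ be any upper bound for $\|w(t_0)\|_\ell$, let $\bar\lambda=\max_I\lambda$, and define
$$\kappa=\ell N+\frac{\bar\lambda}\ell,\qquad\eta=\min\Big\{\frac1{|\log\kappa|},\ \kappa+\frac{\bar\lambda}{\ell^2N}\Big\}.\tag{3.2}$$
From (2.5) and Gronwall's lemma, with no smallness assumption,
$$\sup_I\|w\|_\ell^2+\int_I\|\tau\|_\ell^2\,dt\lesssim N^2.\tag{3.3}$$
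We now assume that $\kappa$ is small. In the two lemmas below we scale to $\ell=1$ and $t_0=0$.

### 3.1. Error estimates

Let $\omega_1=\min(r,1/r)\,\omega$.

**Lemma 3.1 (Errors).** *We have*
$$\int_I\!\int\mathcal R\,\omega_1\,dt\lesssim\kappa^cN,\qquad\int_I\!\int\sigma|\tau||w|\,\omega_1\,dt\lesssim\kappa^cN^2.\tag{3.4}$$
*If $|\Psi|+|\Psi_t|\le\omega$ and $|\Psi_r|\le\omega_1$, then*
$$\int\mu\Psi=2z\Psi(t,0)+O\big(\kappa^c(N+\bar\lambda)\big),\tag{3.5}$$
$$\Big|\int_J\!\int\mu_t\Psi\,dt\Big|\lesssim\eta^cN\quad\text{for every interval }J\subset I.\tag{3.6}$$

**Proof of Lemma 3.1.** By (3.3), $e(r)\lesssim N(1+r)^m$. Hence (2.10) gives $\sigma\min(r,1/r)\lesssim\kappa^{1/m}$ and $\|\sigma\|_{L^2(0,1)}\lesssim\kappa$. Now (3.4) follows from Cauchy–Schwarz, (3.3) and $N\le\kappa$.

Next, $\int\mu\Psi=\int\sigma\phi\Psi\,dr$, and $\sigma\phi$ is cubic in $v+\mathbf k$. Let $\hat e=\min(1,N(1+r)^m)$. By (2.10), replacing $v$ by $Q_z$ costs at most a constant times
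$$\int\Big(\frac{\lambda^2\hat e}{(r+\lambda)^2}+\hat e^3\Big)\omega\,dr\lesssim\lambda N+N^{3/2}.$$
For $Q_z$ we have $\sigma\phi=4z\lambda^2r/(r^2+\lambda^2)^2$. Its integral against $\Psi\,dr$ is $2z\Psi(t,0)+O(\lambda^2)$. This proves (3.5).

For (3.6), write $\Psi=\Psi(t,0)\omega+O(r\omega_1)$. Since $r|\mu_t|\lesssim\mathcal R$, the second part contributes $O(\kappa^cN)$. After an integration by parts in time, the first part is bounded by a constant times the oscillation of $\zeta=\int\mu\omega$ on $I$. We estimate this oscillation in two ways.

First, (3.5) gives $|\zeta|\lesssim\bar\lambda+\kappa^cN$.

Second, let $\beta=\min\{1,(\log r/\log\sqrt\kappa)_+\}$, so that $\|\beta\|_{L^2}+\|\beta_r\|_{L^2}\lesssim|\log\kappa|^{-1/2}$. By (2.6),
$$\int\mu\beta=-\int\phi\beta_r-\int p\beta.$$
By (3.3), the oscillation of this quantity is $O(|\log\kappa|^{-1/2}N)$. Moreover $\int_I\int|\mu_t||\omega-\beta|\,dt\lesssim\kappa^cN$. Indeed, $\sigma/r\lesssim\sqrt\kappa$ on $[\sqrt\kappa,1]$, and $|\omega-\beta|\lesssim r\omega_1$ elsewhere.

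The smaller of the two bounds is $O(\eta^cN)$. ∎

### 3.2. The relative energy

**Lemma 3.2 (Relative energy).** *Let $P$ be a radial solution of $P_t=a\Delta P$ on $I$. Suppose $|\nabla^jP|\le B(1+r)^m$ for $j\le2$, where $B\ge N$. Then*
$$\sup_I\int|w-P|^2\omega^2+\int_I\!\int|\tau-P_r|^2\omega^2\,dt\lesssim\int|w(0)-P(0)|^2\omega^2+\eta^cB^2.\tag{3.7}$$

**Proof of Lemma 3.2.** Let $\Omega=\omega^2$, and expand $|w-P|^2=|w|^2-2\operatorname{Re}(p\bar P)+|P|^2$. We use (2.5) for the first term. For the others, (2.6) gives
$$\frac d{dt}\int p\bar P\Omega=-\int\phi_t(\bar P\Omega)_r-\int\mu_t\bar P\Omega-\bar a\int(p\Omega)_r\bar P_r,$$
$$\frac d{dt}\int|P|^2\Omega=-2\rho_2\int|P_r|^2\Omega-2\operatorname{Re}\int aP_r\bar P\,\Omega_r.$$
We have $|\Omega_r|\lesssim\omega_1$ and $|P_r|\Omega+|P||\Omega_r|\lesssim B\omega_1$. Inserting (2.7), we obtain
$$\begin{aligned}\frac d{dt}\int|w-P|^2\Omega={}&-2\rho_2\int|\tau-P_r|^2\Omega-2\operatorname{Re}\int a(\tau_\perp-P_r)\overline{(p-P)}\,\Omega_r\\&+2\operatorname{Re}\int\mu_t\bar P\Omega+O\Big(\int(B\mathcal R+\sigma|\tau||w|)\omega_1\Big).\end{aligned}$$
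By Lemma 3.1, the time integral of the second line is $O(\eta^cB^2)$. Since $|\Omega_r|\lesssim\Omega$, Young's inequality and Gronwall's lemma conclude the proof. ∎

### 3.3. The modes

Fix a *center* $t_*$. For $t<t_*$ let $\varsigma=r^2/(4a(t_*-t))$, and let $\mathsf L_k$ be the Laguerre polynomials, with $\mathsf L_k(0)=1$. Define
$$H_k=(t_*-t)^k\mathsf L_k(\varsigma),\qquad\psi_k=\frac{\mathsf L_k(\varsigma)e^{-\varsigma}}{2a(t_*-t)^{k+1}},\qquad b_k(t)=\int p\,\psi_k.\tag{3.8}$$
The $H_k$ form a basis of the radial polynomial solutions of $P_t=a\Delta P$. The function $\psi_0$ is the backward heat kernel, and $\psi_k=\partial_t^k\psi_0/k!$. So, for any radial solution $P$ of polynomial growth,
$$\int P\psi_k=\frac{(-1)^k}{k!}\partial_t^kP(t_*,0).$$
This is the coefficient of $H_k$ in the Taylor expansion of $P$ at $(t_*,0)$.

**Proposition 3.3 (One step of the flow).** *Take $t_*=t_0+\ell^2$. For $k\le n$ and $t\in I$ with $t\le t_0+\frac34\ell^2$,*
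$$\ell^{2k}|b_k(t)-b_k(t_0)|\lesssim\eta^cN.\tag{3.9}$$
*If $j\le n$, $0<\nu\le\frac12$ and $t=t_*-\nu^2\ell^2\in I$, then*
$$\Big\|w(t)-\sum_{k\le j}b_k(t_0)H_k(t)\Big\|_{\nu\ell}\lesssim\big(\nu^{2j+2}+\nu^{-1}\eta^c\big)N.\tag{3.10}$$

**Proof of Proposition 3.3.** Scale to $\ell=1$, $t_0=0$. By (2.8),
$$b_k'=-\int\mu_t\psi_k+O\Big(\int\mathcal R|\partial_r\psi_k|\Big),$$
so Lemma 3.1 gives (3.9).

*Step 1. A smooth comparison solution.* By (3.3), there is $t'\in[0,\frac14]$ with $\|\tau(t')\|_1\lesssim N$. We work at this time, with a small $\epsilon>0$ to be chosen.

By (2.13), $\|w\|_{L^2(0,\epsilon)}\lesssim\epsilon^{1/2}N$. Also $\|w\omega\|_{L^2(1/\epsilon,\infty)}\lesssim\epsilon N$. On $J=[\epsilon/2,2/\epsilon]$, the bound (2.13) and the inequality $\partial_r|w|\le|\tau|$ give $|w|\lesssim\epsilon^{-C}N$. Then (2.7) and (2.10) give
$$\|p_r\|_{L^2(J)}\lesssim\epsilon^{-C}N,\qquad\|w_3\|_{L^2(J)}\lesssim\kappa\epsilon^{-C}N.$$
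Cut $p$ off to $J$ and mollify it at scale $\epsilon^{C'}$, with $C'$ large. This yields a compactly supported radial function $P(t')$ with
$$\|P(t')\|_{C^2}\lesssim\epsilon^{-C''}N,\qquad\|(w-P)(t')\,\omega\|_{L^2}\lesssim(\epsilon^{1/2}+\kappa\epsilon^{-C})N.$$
Let $P(t)=e^{a(t-t')\Delta}P(t')$. We have $\kappa\le\eta$. Taking $\epsilon$ to be a small power of $\eta$, Lemma 3.2 gives
$$\|(w-P)(t)\,\omega\|_{L^2}\lesssim\eta^cN\qquad(t'\le t\le t_1).$$

*Step 2. Taylor expansion.* Since $\|P(t')\omega\|_{L^2}\lesssim N$, the heat kernel bounds every derivative of $P$ on $[\frac34,1]\times B_1$ by a constant times $N$. The Taylor coefficients $\int P(t')\psi_k(t')$ equal $b_k(0)+O(\eta^cN)$, by Step 1 and (3.9). So at $t=1-\nu^2$ and for $r\le1$,
$$\Big|P-\sum_{k\le j}b_k(0)H_k\Big|\lesssim\big((\nu+r)^{2j+2}+\eta^c\big)N.$$
This bounds the part $r\le1$ of the norm in (3.10). For $r\ge1$ we have $\omega(r/\nu)\lesssim\nu^{2m}\omega(r)$, so that part is $O(\nu^{m-1}N)$ by (3.3). ∎

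## 4. The modulation equation

**Proposition 4.1 (Motion of the bubble).** *Let $u$ be admissible on $I=[t_0,t_1]$, with $t_1\le t_0+\ell^2$. Fix $t'\in I$, and put $\Lambda=\lambda(t')$ and $\mathcal L=\log(\ell/\Lambda)$. Suppose that, for some $A\in\mathbb C\setminus\{0\}$ and some small $\varepsilon>0$,*
$$\|w(t_0)-A\|_\ell\le\varepsilon|A|,\qquad\ell|A|+\frac{\bar\lambda}\ell\le e^{-1/\varepsilon},\qquad\ell^2|A|\le\frac{\Lambda\mathcal L}{4|a|}.\tag{4.1}$$
*Then, for all $t\in I$,*
$$z(t)-z(t')=\frac{aA}{2\mathcal L}\big(t-t'+O(\varepsilon^c\ell^2)\big).\tag{4.2}$$

**Proof of Proposition 4.1.** Scale to $\ell=1$. We may take $N=C|A|$, and then $\eta\lesssim\varepsilon$ and $\mathcal L\ge1/\varepsilon$. Put $\mathcal D(t)=\|\tau(t)\|_{L^2(0,1)}$. Lemma 3.2 with $P\equiv A$ gives
$$\sup_I\|w-A\|_{L^2(0,1)}+\|\mathcal D\|_{L^2(I)}\le\varepsilon_1|A|,\qquad\varepsilon_1=C\varepsilon^c\ge\varepsilon.$$
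By averaging, there is $R\in[\varepsilon_1^{1/3},2\varepsilon_1^{1/3}]$ with $\int_I|p(t,R)-A|\,dt\lesssim\varepsilon_1^{2/3}|A|$. We also have $R\,e(t,R)\lesssim\varepsilon_1^{2/3}|A|$ and $R\ge\mathcal L^{-1/3}\gg\Lambda$.

We work on the largest interval around $t'$ on which $\Lambda/2\le\lambda\le2\Lambda$. By (2.7),
$$\frac d{dt}\int_\Lambda^R\phi\,dr=a\,p(t,R)-a\,p(t,\Lambda)+O\Big(\int_\Lambda^R\mathcal R\,dr\Big).$$
On $[\Lambda,R]$, Lemma 2.1 gives
$$\sqrt\sigma\lesssim\frac\Lambda r+|A|,\qquad|w|\lesssim\Big(1+\log\frac r\Lambda\Big)^{1/2}\mathcal D.$$
Since $|A|\lesssim\Lambda\mathcal L$, we have $(\Lambda+|A|)\mathcal L^2\lesssim1$. It follows that
$$|p(t,\Lambda)|+\int_\Lambda^R\mathcal R\,dr\lesssim\mathcal D+\mathcal D^2,$$
and the time integral of the right side is $O(\varepsilon_1|A|)$. On the other hand, (2.10) gives
$$\int_\Lambda^R\phi\,dr=z\log\frac{R^2+|z|^2}{\Lambda^2+|z|^2}+O(\varepsilon_1^{2/3}|A|).$$
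On $\{|z|\le2\Lambda\}$, the main term differs from $2\mathcal Lz$ by a function of $z$ with Lipschitz constant $O(\log\mathcal L)$. Therefore
$$2\mathcal L\,(z(t)-z(t'))=aA(t-t')+O\big(\varepsilon_1^{2/3}|A|+|z(t)-z(t')|\log\mathcal L\big),$$
which is (4.2). By the last condition in (4.1), this implies $|z(t)-z(t')|\le\Lambda/4$. So the interval considered is all of $I$. ∎

## 5. Description of the singularity formation

Let $u$ be as in Theorem 1.2, with $\delta_0\le\delta_1$. We write
$$\ell=\sqrt{T-t},\qquad s=-\log(T-t),\qquad N(s)=\|w(t)\|_\ell,$$
and we regard functions of $t$ also as functions of $s$. The modes $b_k$ have center $T$. By (2.15) and (3.3),
$$\sup_{[t,T)}\lambda\lesssim\ell^2N(s).\tag{5.1}$$
Thus Proposition 3.3 applies from any late time $t$ at which $\ell N$ is small, with $\kappa\lesssim\ell N$.

### 5.1. The dominant mode

Consider the property
$$(\mathrm V_n)\qquad e(t,R)\lesssim_\epsilon R^{2n+1-\epsilon}\quad\text{for all small }\epsilon>0,\text{ whenever }T-R^2\le t<T.$$
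By a dyadic decomposition, $(\mathrm V_n)$ implies $N\lesssim_\epsilon\ell^{2n-\epsilon}$ when $m=2n+4$. Conversely, by (3.3), a bound $N\lesssim\ell^\alpha$ for any one value of $m$ implies $e(t,R)\lesssim R^{\alpha+1}$ for small $R$.

**Proposition 5.1 (Dichotomy).** *Property $(\mathrm V_0)$ holds. Either $(\mathrm V_n)$ holds for every $n$, or there is $n\ge0$ with the following property. Put $b=b_n$ and $A=b\,\ell^{2n}$. For large $s$, we have $b\ne0$ and*
$$\|w(t)-bH_n(t)\|_\ell\lesssim s^{-c}|A|,\qquad\Big|\frac{b(s')}{b(s)}-1\Big|\lesssim s^{-c}\quad(|s'-s|\le1).\tag{5.2}$$

**Proof of Proposition 5.1.**

*Step 1. Proof of $(\mathrm V_0)$.* Take $n=0$. For late $t$ we have $\ell N\le2\delta_0$. Since $|b_0|\lesssim N$, (3.10) gives
$$N(s+S)\le C(1+\nu^{-1}\eta^c)N(s),\qquad\nu=e^{-S/2}.$$
Choose $\nu$ with $2C\le\nu^{-1/2}$, and then $\delta_0$ so small that $\eta^c\le\nu$. Iteration, with (3.3) at intermediate times, gives $N\lesssim\ell^{-1/2}$. Hence $\eta\to0$, and the argument can be repeated with any small $\nu$. This proves $(\mathrm V_0)$.

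*Step 2. The lower modes.* Assume $(\mathrm V_n)$, and take $m=2n+4$. Then $\kappa$ decays exponentially in $s$, so $\eta\lesssim1/s$. Put
$$Y=\ell^{-2n}N,\qquad\bar Y(s)=\sup_{s'\ge s}e^{-(s'-s)/2}Y(s')<\infty.$$
For $k<n$ we have $|b_k|\lesssim\ell^{-2k}N\to0$. Summing (3.9) from $s$ to infinity therefore gives $\ell^{2k-2n}|b_k|\lesssim s^{-c}\bar Y$. Let $S\ge\log4$ and $\ell'=e^{-S/2}\ell$. At time $s+S$, (3.10) yields
$$\ell'^{-2n}\|w-b(s)H_n\|_{\ell'}\le Ce^{-S}Y(s)+Ce^{(n+1)S}s^{-c}\bar Y(s).\tag{5.3}$$
Since $|b|\lesssim Y$, it follows that $\bar Y(s+S)\le C\bar Y(s)$ for fixed $S$ and large $s$, with $C$ independent of $S$. By (3.3),
$$\bar Y(s)\le C_SY(s)+e^{-S/2}\bar Y(s+S).$$
Taking $S$ large, we conclude that $\bar Y\lesssim Y$.

*Step 3. The alternative.* For each fixed $S\ge\log4$ and large $s$, we now have
$$Y(s+S)\le C|b(s)|+Ce^{-S}Y(s),\qquad\sup_{s\le s'\le s+S}|b(s')-b(s)|\le C_Ss^{-c}Y(s),$$
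with $C$ independent of $S$.

If $b=o(Y)$, the first inequality gives $Y\lesssim_\epsilon e^{-(1-\epsilon)s}$ for all $\epsilon>0$. This is $(\mathrm V_{n+1})$.

Otherwise there is $K\ge4C$ such that $Y\le K|b|$ at arbitrarily late times. Fix $S$ with $Ce^{-S}\le\frac14$. At such a time,
$$Y(s+S)\le\tfrac K2|b(s)|\le K|b(s+S)|.$$
So the inequality persists, and $Y\lesssim|b|$ for all large $s$. This gives the second estimate in (5.2). The first follows from (5.3), applied from time $s-S$ with $S=c'\log s$ and $c'$ small. ∎

If $(\mathrm V_n)$ holds for all $n$, then (5.1) gives $\lambda=O((T-t)^j)$ for all $j$. In Sections 5.2 and 5.3 we assume the other alternative, and we set $L=n+1$. By (5.2),
$$N\sim|A|,\qquad-\log(\ell|A|)=\big(n+\tfrac12\big)s+O(s^{1-c}),\tag{5.4}$$
$$\|w(t)-A\|_{\nu\ell}\lesssim(\nu^2+\nu^{-1}s^{-c})|A|\qquad(0<\nu\le1).\tag{5.5}$$

### 5.2. A lower bound on the scale

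In this subsection we fix a large $s$, call the corresponding time $t_c$, and rescale so that $T-t_c=1$. We write $A$ for the rescaled value of $A(t_c)$. Thus $s/4\le\log(1/|A|)\lesssim s$, and $\lambda\lesssim|A|$ on $W=[t_c-\frac12,t_c+\frac12]$.

**Lemma 5.2 (Passage to small scales).** *Let $|t_*-t_c|\le s^{-1}$ and $0<d\le s^{-2}$. Assume one of the following:*

*(i) $d\ge s^{-13}$;*

*(ii) $\lambda(t)\lesssim|A|\big(d/s+(t_*-t)^2\big)$ for $t_*-\frac14\le t\le t_*$.*

*Then the first two conditions in (4.1) hold on $[t_*-d,t_*]$, at scale $\sqrt d$, with $\varepsilon=s^{-c}$.*

**Proof of Lemma 5.2.** Let $\varrho_0=s^{-c_0}$, with $c_0$ small. For $\sqrt d\le\varrho\le\varrho_0$, let $\kappa(\varrho)$ and $\eta(\varrho)$ be the quantities (3.2) for the interval $[t_*-\varrho^2,t_*]$, computed with $N=|A|$.

In both cases $\kappa(\varrho)\le e^{-s/5}$, which gives the second condition in (4.1). In case (i), $\eta(\varrho)\lesssim1/s$ and there are $O(\log s)$ dyadic scales. In case (ii),
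$$\eta(\varrho)\lesssim\varrho|A|+\frac d{s\varrho^2}+\varrho^2.$$
In either case, the sum of $\eta(\varrho)^c$ over the dyadic scales is bounded by a negative power of $s$.

Let $N_*(\varrho)=\|w(t_*-\varrho^2)\|_\varrho$. Let $b_*(\varrho)$ be the zeroth mode with center $t_*$, at time $t_*-\varrho^2$. By (5.5) and (5.2),
$$N_*(\varrho_0)\lesssim|A|,\qquad b_*(\varrho_0)=A(1+O(s^{-c})).$$
Fix $\nu$ small and then $K$ large. If $N_*(\varrho)\le K|A|$, then Proposition 3.3 with $j=0$, together with (3.3), gives
$$N_*(\nu\varrho)\le C|b_*(\varrho)|+\tfrac K2|A|,\qquad|b_*(\varrho')-b_*(\varrho)|\lesssim_{\nu,K}\eta(\varrho)^c|A|\quad(\nu\varrho\le\varrho'\le\varrho).$$
By induction, $N_*\lesssim|A|$ and $b_*=A(1+O(s^{-c}))$ on all of $[\sqrt d,\varrho_0]$.

Finally apply (3.10) with $j=0$, from the scale $s^{c'}\sqrt d$ down to $\sqrt d$, with $c'$ small. This gives $\|w(t_*-d)-A\|_{\sqrt d}\le s^{-c}|A|$. ∎

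**Lemma 5.3 (Lower bound).** *For large $s$, we have $\max_W\lambda>s^{-6}|A|$.*

**Proof of Lemma 5.3.** Suppose not. Let $t'$ maximize $\lambda(t)-|A|(t-t_c)^2$ on $W$. Put $\Lambda=\lambda(t')$ and $\gamma=\Lambda/|A|\le s^{-6}$. Comparison with $t=t_c$ gives $|t'-t_c|\le\sqrt\gamma$. Hence
$$\lambda(t)\le\Lambda+|A|\big(2\sqrt\gamma\,|t-t'|+|t-t'|^2\big)\quad\text{on }W.\tag{5.6}$$
Let $d'=\gamma\log(1/\Lambda)/(16|a|)$. Then $\gamma s\lesssim d'\lesssim\gamma^{5/6}$. By (5.6), $\lambda(t'\pm d')\le(1+o(1))\Lambda$, where $o(1)$ refers to $s\to\infty$.

Again by (5.6), case (ii) of Lemma 5.2 holds with $t_*=t'+d'$ and $d=2d'$. Since $\Lambda\le d\le1$, the number $\mathcal L=\log(\sqrt d/\Lambda)$ lies between $\frac12\log(1/\Lambda)$ and $\log(1/\Lambda)$. So the last condition in (4.1) also holds, and Proposition 4.1 gives
$$z(t'\pm d')=z(t')\pm X+o(\Lambda),\qquad|X|=\frac{|aA|d'}{2\mathcal L}\ge\frac\Lambda{32}.$$
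By the parallelogram identity, one of the two numbers $|z(t'\pm d')|^2$ is at least $(1+32^{-2}-o(1))\Lambda^2$. This is a contradiction. ∎

### 5.3. Derivation of the blowup speed

We return to the original variables.

**Proposition 5.4 (Sharp rate).** *There is $z_*\ne0$ such that $z(t)=z_*\lambda_L(t)\,(1+O(s^{-c}))$.*

**Proof of Proposition 5.4.**

*Step 1. A difference equation.* Let $\tilde b(s)=\int_s^{s+1}b\,ds'$. By (5.2), $\tilde b=b(1+O(s^{-c}))$ and $\tilde b_s=O(s^{-c}|b|)$. Define
$$z_\circ=-\frac{a\,\tilde b\,\ell^{2L}}{L(2L-1)s},\qquad Z=\frac z{z_\circ}.$$
By (5.1), $|Z|\lesssim s$. By Lemma 5.3, $|Z|>s^{-6}$ at arbitrarily late times.

Suppose that $|Z(s)|\ge s^{-8}$, and put $h=s^{-12}$. Then $s^{-9}\ell^2|A|\lesssim\lambda\lesssim\ell^2|A|$. By case (i) of Lemma 5.2, Proposition 4.1 applies on $[t,t+h\ell^2]$ with $t'=t$. By (5.4), $2\mathcal L=(2L-1)s+O(s^{1-c})$. So, for $0\le h'\le h$,
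$$z(s+h')-z(s)=-Lz_\circ(s)\big(h'+O(hs^{-c})\big).$$
Also $z_\circ(s+h')=z_\circ(s)(1-Lh'+O(hs^{-c}))$. Hence, for a fixed $c_1>0$,
$$Z(s+h')-Z(s)=Lh'(Z(s)-1)+O\big(hs^{-c_1}(1+|Z(s)|)\big).\tag{5.7}$$
In particular,
$$|Z(s)|\ge s^{-8}\ \text{ and }\ |Z(s)-1|\ge s^{-c_1/2}\quad\Longrightarrow\quad|Z(s+h)-1|\ge\big(1+\tfrac h2\big)|Z(s)-1|.\tag{5.8}$$

*Step 2. Convergence of $Z$.* If $|Z-1|\ge1+s^{-8}$ at a late time, then (5.8) can be iterated indefinitely. This forces exponential growth of $Z$, contrary to $|Z|\lesssim s$. So $|Z-1|<1+s^{-8}$ for all large $s$.

Suppose next that $|Z|\le s^{-7}$ at arbitrarily late times. By continuity there are arbitrarily late intervals $[s',s'']$ on which $s^{-7}\le|Z|\le s^{-6}$, with $|Z(s')|=s'^{-7}$ and $|Z(s'')|=s''^{-6}$. Summing (5.7) over such an interval gives
$$Z(s'')-Z(s')=-L(s''-s')(1+o(1))+O(s'^{-12}).$$
Hence $Z(s'')=-(1+o(1))s''^{-6}$, which contradicts the previous paragraph.

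So $|Z|>s^{-7}$ for all large $s$. Now (5.8) and $|Z|\lesssim s$ force $|Z-1|<s^{-c_1/2}$. That is,
$$z=-\frac{a\,b\,\ell^{2L}}{L(2L-1)s}\big(1+O(s^{-c})\big).\tag{5.9}$$

*Step 3. The equation for $b$.* Let $G=\int(p+\mu)\psi_n$. We have $\psi_n(t,0)=\ell^{-2L}/(2a)$ and $\partial_t\psi_n(t,0)=L\ell^{-2L-2}/(2a)$. Use (2.8), (3.4) and (3.5), noting that $\kappa\lesssim e^{-s/4}$. For $s\le s'\le s+1$ we get
$$G=b+\frac z{a\ell^{2L}}+O(e^{-cs}|b|),\qquad G(s')-G(s)=\frac La\int_s^{s'}\frac z{\ell^{2L}}\,ds''+O(e^{-cs}|b|).$$
With (5.9) and (5.2), these give $G=b(1+O(1/s))$ and
$$\frac{G(s')}{G(s)}=1-\frac1{2L-1}\log\frac{s'}s+O(s^{-1-c}).$$
The errors are summable. Hence $G=G_*s^{-1/(2L-1)}(1+O(s^{-c}))$ for some $G_*\ne0$. Inserting this into (5.9) proves the proposition. ∎

### 5.4. Convergence of the remainder

**Proof of Theorem 1.2, except for its last assertion.** By (2.11) and $(\mathrm V_0)$,
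$$\|\nabla(u(t)-Q_{z(t)})\|_{L^2(B_R)}\lesssim R^{1/2}\qquad(T-R^2\le t<T)$$
for small $R$. Outside $B_R$, $\nabla u(t)$ converges in $L^2$ and $\nabla Q_{z(t)}\to0$. This proves (1.4). In the first alternative of Proposition 5.1, $u$ is therefore flat.

In the second alternative, Proposition 5.4 lets us replace $z(t)$ by $z_*\lambda_L(t)$, since this changes $Q_z$ by $o(1)$ in $\dot H^1$. It also gives $N\lesssim1/s$. By (2.10), (3.3) and (5.1), the energy of $u(t)$ in $\{R/2<|x|<2R\}$ is $O(R^2/|\log R|^2)$ for $t\ge T-R^2$. So (2.1) gives
$$|\nabla^2u^*|\lesssim\frac1{r|\log r|}$$
near the origin. Together with Section 2.1, this shows $\Delta u^*\in L^2$. Thus $u$ has index $L$. ∎

## 6. Exclusion of flat blowup for the heat flow

Let $\rho_1=0$. After rescaling time, $a=1$ and $v_t=\tau$. Assume for contradiction that $(\mathrm V_n)$ holds for every $n$. Then, for all $j$,
$$e(t,R)+\lambda(t)\lesssim_jR^j\qquad(T-R^2\le t<T).\tag{6.1}$$
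Define
$$\mathcal H(s)^2=\int|w|^2e^{-r^2/(4\ell^2)}.$$
By (6.1), $\mathcal H$ decays faster than every exponential in $s$.

For the weight $\omega=\exp(-\gamma r^2/(T'-t))$ with $0<\gamma\le\frac38$, identity (2.5) and Young's inequality give
$$\frac d{dt}\int|w|^2\omega\le-\frac12\int|\tau|^2\omega.$$
Taking $(\gamma,T')=(\frac14,T)$ shows that $\mathcal H$ is nonincreasing. Taking $\gamma=\frac38$ and $T'=T+\ell^2/2$, with $\ell$ frozen at a given time, and using (2.15), we get
$$\lambda\lesssim\ell\,\mathcal H.\tag{6.2}$$

**Proposition 6.1 (Doubling).** *If $s_1$ and $M$ are large enough and $\mathcal H(s_1)\le e^{-M}$, then $\mathcal H(s_1+4/M)\le e^{-2M}$.*

**Proof of Proposition 6.1.** All constants below are independent of $s_1$ and $M$. Put
$$y=r/\ell,\qquad y_1=e^{-M/10},\qquad K=\lceil M^3\rceil,\qquad R=K^{-1/2}.$$

*Step 1. A scalar equation.* Choose an oriented orthonormal frame along $v$ which is parallel in $r$, and parallel in $t$ at $r=1$. In this frame $D_r=\partial_r$ and $D_t=\partial_t+i\alpha$, where $\alpha(t,1)=0$ and $|\alpha_r|\le|v_t||v_r|$. Let $q(s,y)\in\mathbb C$ be the coordinate of $\ell w$. From (2.4) and $\sigma_r=w_3-\sigma(2-\sigma)/r$ we obtain
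$$q_s+\mathcal Aq=-\ell^2Vq,\qquad\mathcal A=-\Delta_y+\frac y2\partial_y+\frac12,\qquad V=\frac{2\sigma}{r^2}-\frac{w_3}r+i\alpha.$$

For $r\ge\ell$, (6.1), (2.10) and Section 2.1 give $|\nabla u|+|u_t|+\sigma/r^2\lesssim1$. Also $\|v_t\|_{L^2(1,\infty)}\lesssim1$. Hence $|V|\lesssim1$ for $r\ge\ell$.

For $s\ge s_1$ and $y_1/2\le y\le3$, (6.2) and (2.10) give $\sqrt\sigma\lesssim e^{-M}/y_1$. Apply (2.1) on balls of radius $y_1\ell/2$. For $s\ge s_1+1/M$ and $y_1\le y\le1$ this gives $\ell|\nabla u|+\ell^2|u_t|\lesssim e^{-M}y_1^{-3}$. Altogether,
$$\ell^2|V|\lesssim\epsilon:=e^{-s_1}+e^{-M}\qquad(s\ge s_1+1/M,\ y\ge y_1).\tag{6.3}$$

*Step 2. Estimates near the origin.* Put
$$\mathcal D=\ell\|\tau\|_{L^2(0,R\ell)},\qquad\mathcal N=R^{-1}\|q\|_{L^2(0,2R)}.$$
Let $g(s)=\vartheta(s)e^{K(s-s_1-2/M)}$. Here $\vartheta$ increases smoothly from $0$ to $1$ on $[s_1+1/M,s_1+2/M]$, with $|\vartheta'|\lesssim M$.

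Use (2.5) with the weight $\chi(y/R)^2$, multiply by $g^2$, and integrate in $s$. Since $KR^2=1$, we get
$$\|g\mathcal D\|_{L^2_s}\lesssim\|g\mathcal N\|_{L^2_s}+1.\tag{6.4}$$
The right side is finite by (6.1).

On $[y_1,R]$ we have $\sigma/y\le1$, so (2.4) gives $\|q_y\|_{L^2(y_1,R)}\lesssim\mathcal D+\mathcal N$. It follows that $|q|\lesssim\sqrt M(\mathcal D+\mathcal N)$ on this interval. Finally, (2.13) gives
$$\|q\|_{L^2(0,\sqrt{y_1})}\lesssim y_1^{1/4}(\mathcal D+\mathcal N).\tag{6.5}$$

*Step 3. Removal of the hole.* Let $\beta$ be a fixed smooth function of $(\log y)/M$, equal to $0$ for $y\le y_1$ and to $1$ for $y\ge\sqrt{y_1}$. Then $|\beta_y|\lesssim(My)^{-1}$ and $|\Delta\beta|\lesssim(My)^{-2}$. The function $U=g\beta q$ solves
$$(\partial_s+\mathcal A-K)U=F+F',$$
where
$$F=-\ell^2VU+(g'-Kg)\beta q,\qquad F'=g\Big(-2\beta_yq_y-q\Delta\beta+\frac y2\beta_yq\Big).$$
Let $\|\cdot\|$ be the norm of $L^2(ds\,e^{-y^2/4}y\,dy)$, and put $\mathcal X=\|U\|+\|g\mathcal N\|_{L^2_s}<\infty$. By (6.3) and Step 2,
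$$\|F\|\lesssim\epsilon\mathcal X+1,\qquad\|F'\|_{L^2_sL^1(y\,dy)}\lesssim M^{-1/2}(\mathcal X+1).\tag{6.6}$$

*Step 4. The Carleman estimate.* The functions $\mathsf L_k(y^2/4)/\sqrt2$ form an orthonormal basis of $L^2(e^{-y^2/4}y\,dy)$. They are eigenfunctions of $\mathcal A$ with eigenvalues $k+\frac12$. The classical bound $|\mathsf L_k(x)|\le e^{x/2}$ shows that they are uniformly bounded on $[0,1]$.

Denote coefficients in this basis by a subscript $k$. The Fourier transform in $s$ gives
$$\|U_k\|_{L^2_s}\le\frac{\|F_k\|_{L^2_s}+\|F'_k\|_{L^2_s}}{|k+\frac12-K|}.$$
Here $\sum_k\|F_k\|_{L^2_s}^2=\|F\|^2$. Since $F'$ is supported in $y\le1$, we also have $\|F'_k\|_{L^2_s}\lesssim\|F'\|_{L^2_sL^1}$. Therefore $\|U\|\lesssim\|F\|+\|F'\|_{L^2_sL^1}$, and
$$R^{-1}\|U\|_{L^2_sL^2(0,2R)}\lesssim\sum_{k\le2K}\|U_k\|_{L^2_s}+\sqrt K\Big(\sum_{k>2K}\|U_k\|_{L^2_s}^2\Big)^{1/2}\lesssim\|F\|+\log K\,\|F'\|_{L^2_sL^1}.$$
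Combining these bounds with (6.4)–(6.6), we find
$$\mathcal X\lesssim1+\big(\epsilon+M^{-1/2}\log M+M^{3/2}y_1^{1/4}\big)(\mathcal X+1).$$
So $\mathcal X\lesssim1$, and hence $\|g\mathcal H\|_{L^2_s}\lesssim1$. On $[s_1+3/M,s_1+4/M]$ we have $g\ge e^{M^2}$. Since $\mathcal H$ is nonincreasing,
$$\mathcal H(s_1+4/M)\lesssim\sqrt M\,e^{-M^2},$$
which proves the proposition. ∎

**End of the proof of Theorem 1.2.** Iterate Proposition 6.1 with $M,2M,4M,\dots$. This gives $\mathcal H(s_1+8/M)=0$. By (6.2), $\lambda$ then vanishes at a time before $T$, which is impossible. So the second alternative of Proposition 5.1 holds, and $u$ has a finite index. ∎

**Proof of Corollary 1.3.** Put $\|g\|_{\mathcal E}^2=\int(g_r^2+g^2/r^2)$. Theorem 1.1 of [K] states the following. If a finite-energy solution of (1.2) blows up at $T<\infty$, then there are $j\in\mathbb Z$, $\iota=\pm1$, a scale $\hat\lambda(t)=o(\sqrt{T-t})$, and a finite-energy function $\varphi^*$ with $\varphi^*(0)=0$, such that
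$$\big\|\varphi(t)-j\pi-2\iota\arctan(r/\hat\lambda(t))-\varphi^*\big\|_{\mathcal E}\to0.$$
By symmetry we may take $j=0$ and $\iota=1$. The solution is smooth for positive times.

With $g=\varphi-2\arctan(r/\hat\lambda)$, we have
$$|w|=\Big|\varphi_r-\frac{\sin\varphi}r\Big|\le|g_r|+\frac{|g|}r.$$
So (1.5) holds for small $r_0$, and Theorem 1.2 applies. Both $\hat\lambda$ and $|z|$ are asymptotic to the first zero of $\cos\varphi$, which gives the stated rate. ∎

## 7. The trapped regime and the construction

**Proof of Theorem 1.1.** Let $n=L-1$. We aim at blowup time $T=1$, and we keep the notation $\ell,s,N,H_k,b_k$, $b=b_n$ and $A=b\ell^{2n}$, all with center $1$. We take $r_0=\infty$ and $\delta=\frac1{10}$. Below, $o(1)$ denotes a quantity that tends to $0$ with a small parameter $\epsilon$, uniformly in time and in $\xi$.

*Step 1. The initial data.* For $\xi=(\xi_0,\dots,\xi_n)\in\mathbb C^L$ with $|\xi|<2\delta$, let
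$$P=\epsilon\Big(H_n+\sum_{k<n}\xi_kH_k\Big),\qquad z_0=-(1+\xi_n)\frac{a\epsilon}{2L|\log\epsilon|}.$$
Define $u_0$ through its stereographic coordinate
$$f_0(r)=\frac1r\Big(z_0+\frac12\chi\Big(\frac r{|\log\epsilon|}\Big)\int_0^rP(0,r')\,r'dr'\Big).$$
Then $u_0$ is smooth and equals $Q_{z_0}$ for large $r$.

The function $P_0=2r^{-1}(rf_0)_r$ equals $P(0)$ for $r\le|\log\epsilon|$. It vanishes for $r\ge2|\log\epsilon|$, and it is $O(\epsilon(1+r)^{2n})$. Differentiating the inverse stereographic projection gives $|w(0)-P_0|\lesssim\sqrt\sigma\,|P_0|$. Hence
$$\|w(0)\|_{L^2}=o(1),\qquad\|w(0)-P(0)\|_1=o(\epsilon),\qquad z(0)=z_0(1+o(1)).$$
By (2.11), $u_0-Q_{z_0}$ is $o(1)$ in $\dot H^1$. The norm $\|w\|_{L^2}$ is nonincreasing, so the solution is admissible as long as it exists.

Put $\mathcal L=-\log(\ell|A|)$ and $z_\circ=-aA\ell^2/(2L\mathcal L)$. Define $\Xi(t,\xi)\in\mathbb C^L$ by
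$$\Xi_k=\frac{b_k\ell^{2k}}A\quad(k<n),\qquad\Xi_n=\frac z{z_\circ}-1.$$
Then $b(0)=\epsilon(1+o(1))$ and $\Xi(0,\xi)=\xi+o(1)$. We call the solution *trapped on* $[0,t_2]$, with $t_2<1$, if it exists there and satisfies $b\ne0$, $\mathcal L\ge1$ and $|\Xi|\le\delta$.

*Step 2. Bounds in the trapped regime.* We claim that a trapped solution satisfies
$$N\lesssim|A|,\qquad\eta=o(1),\qquad\frac{b(s')}{b(s)}=1+o(1)\quad(|s'-s|\le1).\tag{7.1}$$
Fix $S$ large and then $K$ large. We argue by induction on $s\in S\mathbb N$, assuming $N(s)\le K|A(s)|$ and $\ell|A(s)|\le2\epsilon$.

On the trapped part of $[s,s+S]$, (3.3) gives $|A|\lesssim N\lesssim_{S,K}|A(s)|$. Also $\lambda\lesssim|z_\circ|\lesssim\ell^2|A|$ there. Hence $\kappa\lesssim_{S,K}\epsilon$ and $\eta=o(1)$. By (3.9), $b=b(s)(1+o(1))$ on this interval. If the whole interval is trapped, then (3.10) and $|\Xi|\le\delta$ give
$$N(s+S)\le C|A(s)|+C\big(e^{-(n+1)S}+o(1)\big)K|A(s)|\le\tfrac K2e^{-nS}|A(s)|.$$
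This closes the induction and proves (7.1).

In particular $\mathcal L\ge\frac12|\log\epsilon|$. Also $|b|$ and $\lambda$ are bounded below, uniformly in $\xi$, on compact subintervals of $[0,1)$.

*Step 3. Improved bound.* We claim that, if the solution is trapped on $[0,t_2]$ and $\Xi(t_2)=0$, then $|\Xi|\le\delta/2$ on $[0,t_2]$.

For $k<n$ we have $b_k(t_2)=0$. Summing (3.9) from $t$ to $t_2$ and using (7.1) gives $\Xi_k(t)=o(1)$. In particular $\xi_k=o(1)$ for $k<n$.

Next we show that
$$\|w(t)-bH_n(t)\|_{L^2(0,\ell)}=o(1)\,\ell|A|\quad\text{on }[0,t_2].\tag{7.2}$$
Fix a large $S'$. For $s\le S'$, (7.2) follows from Lemma 3.2 with the polynomial $P$ of Step 1. For $s\ge S'$, (3.10) applied from time $s-S'$ bounds the left side by $(Ce^{-S'}+o(1))\ell|A|$. Since $S'$ is arbitrary, (7.2) follows.

For a fixed small $\nu$, (7.1) and (7.2) give $\|w(t)-A\|_{\nu\ell}\lesssim(\nu^2+o(1))|A|$. Since $|\Xi_n|\le\delta$, we have $\log(\nu\ell/\lambda)=\mathcal L(1+o(1))$ and $\lambda\mathcal L\sim\ell^2|A|$. So Proposition 4.1 applies at scale $\nu\ell$. For $t\le t'\le\min(t+\nu^2\ell^2,t_2)$ it gives
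$$z(t')-z(t)=z_\circ(t')-z_\circ(t)+O\big(\nu^{2+c}+o(1)\big)|z_\circ(t)|.$$
Sum this over consecutive intervals from $t$ to $t_2$, where $z=z_\circ$. By (7.1), the values of $|z_\circ|$ at their left endpoints add up to $O(\nu^{-2}|z_\circ(t)|)$. Hence $|\Xi_n|\lesssim\nu^c+o(1)$. Choosing $\nu$ small, and then $\epsilon$ small, proves the claim.

*Step 4. The degree argument.* Let $\mathcal O_t$ be the set of $\xi$ whose solution is trapped on $[0,t]$ with $\max_{[0,t]}|\Xi|<\delta$. By continuous dependence and Step 2, the set $\mathcal O=\{(t,\xi):\xi\in\mathcal O_t\}$ is relatively open in $[0,1)\times\mathbb C^L$.

Let $(t,\xi)$, with $t<1$, lie in its closure. The corresponding solution exists on $[0,t]$. Indeed, $\lambda$ stays bounded below by Step 2, whereas blowup forces $\lambda\to0$ by Lemma 2.2. So this solution is trapped on $[0,t]$. If $(t,\xi)$ is a boundary point, then $\max_{[0,t]}|\Xi|=\delta$, and Step 3 shows that $\Xi(t,\xi)\ne0$.

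By the homotopy invariance of the Brouwer degree on varying domains,
$$\deg(\Xi(t,\cdot),\mathcal O_t,0)=\deg(\Xi(0,\cdot),\mathcal O_0,0)=1\qquad(0\le t<1).$$
The compact sets $\overline{\mathcal O_t}$ are therefore nonempty, and they decrease with $t$. Take $\xi$ in their intersection.

The corresponding solution is trapped on all of $[0,1)$. Thus $\lambda\sim|z_\circ|\to0$, and the solution blows up at $T=1$. By (7.1),
$$\limsup_{s\to\infty}\Big|\frac{\log\lambda}s+L\Big|<\frac12$$
when $\epsilon$ is small. Theorem 1.2 applies, and this bound excludes both flatness and every index other than $L$. Finally, a scaling and a rotation turn $Q_{z_0}$ into $Q$. ∎
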